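\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\A}{\mathbf A}
\newcommand{\one}{\mathbf 1}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CDf}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CR}{\mathcal R}
\newcommand{\CW}{\mathcal W}
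\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Domain walls between vacuum manifolds]{Relativistic Domain Walls between Two Vacuum Manifolds and Two-Phase Wave Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the limit $\ve\to0$ of the semilinear wave system
\[
\Box u=\ve^{-2}\nabla F(u),\qquad u\in\R^N,
\]
when the potential $F$ vanishes on two disjoint compact manifolds. In the limit, the two phases are separated by a timelike hypersurface of zero mean curvature, and the field is a wave map on each side. Its two traces are the ends of a minimal connecting orbit, and its normal derivatives satisfy the dual transmission condition. We prove convergence to this system for as long as it has a smooth solution, in every dimension, for data that are well prepared only in the sense of energy. The potential is subject to Morse--Bott conditions and needs no symmetry. This gives the hyperbolic counterpart of the Keller--Rubinstein--Sternberg limit. Earlier theorems treat a wall in a scalar field, or a single vacuum manifold without a wall.

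The proof uses a nonlocal vector field on the space of all one-dimensional profiles, which resembles an infinitesimal version of the quasi-minimal connecting orbits of Fei, Lin, Wang and Zhang. The first variation of the energy along this field is bounded by the excess energy of the profile. The field therefore replaces a Noether symmetry, and yields the transmission condition up to a defect. A relative energy argument shows that the defect vanishes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and related results}

A relativistic field with disconnected vacuum set can form domain walls \cite{VS}. The standard model is
\begin{equation}\label{eq:flat}
\pa_t^2u-\Delta u+\ve^{-2}\nabla F(u)=0,
\end{equation}
where $F\ge0$ and $\ve$ is the thickness of the wall. For a scalar field and a double-well potential, formal asymptotics \cite{Neu} predict that the wall sweeps out a timelike hypersurface of zero mean curvature. This was proved by Jerrard \cite{J}. Galv\~ao-Sousa and Jerrard \cite{GJ} treated accelerating fronts, and del Pino, Jerrard and Musso \cite{DJM} constructed solutions with a precise description of the layer. A conditional result is in \cite{BNO}.

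A different limit occurs when $u$ is vector-valued and $F$ vanishes on one connected manifold. There is then no wall, and well-prepared solutions approach wave maps into that manifold. We refer to Keller and Rubinstein \cite{KR} for the formal theory, to Shatah \cite{Sh} for weak limits with values in a sphere, and to Shatah and Zeng \cite{SZ} for general targets.

This paper concerns the case where both effects are present: $F$ vanishes on two manifolds $\Sigma_-$ and $\Sigma_+$. This happens, for instance, when a discrete and a continuous symmetry are broken together. Massless waves of finite amplitude then travel in each phase and hit the wall. One has to determine how the wall reflects and transmits them, and to derive the answer from \eqref{eq:flat}.

For the gradient flow, the corresponding question goes back to Rubinstein, Sternberg and Keller \cite{RSK1,RSK2}. Lin, Pan and Wang \cite{LPW} showed for minimizers that the two traces on the interface form a \emph{minimal pair}, that is, they are the ends of an energy-minimizing heteroclinic. Fei, Lin, Wang and Zhang \cite{FLWZ} derived the full parabolic limit, including a condition on the normal derivatives, when the wells are the two components of $O(n)$. Liu \cite{Liu} obtained the bulk equations and the minimal pair condition for potentials that depend on the distance to the wells. X.~Wang gave a modulated energy treatment of the $O(n)$ model \cite{W1} and studied the limiting parabolic system \cite{W2}.

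None of these works considers the wave equation. To our knowledge, the coupled limit of \eqref{eq:flat} had not been derived for any potential. We derive it for all potentials whose wells and minimal connecting orbits are nondegenerate in the sense described next.

\subsection{Presentation of the problem and main results}

Our first assumption is on the wells.
\begin{itemize}
\item[(H1)] $F\in C^\infty(\R^N;[0,\infty))$ vanishes exactly on $\Sigma=\Sigma_-\cup\Sigma_+$, where $\Sigma_\pm$ are disjoint compact connected submanifolds without boundary, and $\ker\nabla^2F(p)=T_p\Sigma$ for $p\in\Sigma$. For large $|p|$ we have $F(p)\ge c|p|^2$ and $|\nabla F(p)|\le CF(p)$.
\end{itemize}
Let $\dist_F$ be the pseudo-distance on $\R^N$ with length element $\sqrt{2F(p)}\,|\mathrm dp|$, and put
\[
\sigma=\dist_F(\Sigma_-,\Sigma_+),\qquad E(U;I)=\int_I\Big(\frac12|U'|^2+F(U)\Big)\ud z .
\]
By Young's inequality, the energy of a path is at least its weighted length. A \emph{minimal connecting orbit} is a map $q:\R\to\R^N$ with $\dist(q(z),\Sigma_\pm)\to0$ as $z\to\pm\infty$ and $E(q;\R)=\sigma$. It satisfies $q''=\nabla F(q)$ and $|q'|^2=2F(q)$. A \emph{Jacobi field} along $q$ is a bounded solution of
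\begin{equation}\label{eq:jacobi}
-j''+\nabla^2F(q)j=0 .
\end{equation}
\begin{itemize}
\item[(H2)] There is a smooth family $(q_m)_{m\in\CM}$ of minimal connecting orbits, indexed by a nonempty closed manifold, such that every minimal connecting orbit is $q_m(\cdot+s)$ for exactly one $(m,s)$. There are smooth maps $p_\pm:\CM\to\Sigma_\pm$ and $\alpha>0$ such that $q_m(z)-p_\pm(m)$ and its derivatives in $(m,z)$ are $O(e^{-\alpha|z|})$ as $z\to\pm\infty$. The map $(\mu,s)\mapsto\pa_mq_m\,\mu+sq_m'$ is a bijection from $T_m\CM\times\R$ onto the Jacobi fields along $q_m$.
\item[(H3)] The set of minimal pairs $\CP=\{(p_-(m),p_+(m)):m\in\CM\}$ is a submanifold of $\Sigma_-\times\Sigma_+$, and $(p_-,p_+):\CM\to\CP$ is a submersion.
\end{itemize}
The components of $\CM$ and $\CP$ may have different dimensions. Several orbits may have the same ends, so the wall may have internal degrees of freedom.

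We work on $M=[0,T]\times S$, where $S$ is a closed connected manifold of dimension $d\ge1$. It carries a smooth metric $g$ of signature $(-,+,\dots,+)$ for which the slices are spacelike and $\pa_t$ is timelike. The equation is
\begin{equation}\label{eq:main}
\Box_gu_\ve=\ve^{-2}\nabla F(u_\ve).
\end{equation}
A \emph{solution} is a map $u_\ve\in H^2(M;\R^N)$ that satisfies \eqref{eq:main} almost everywhere and has $F(u_\ve(0))\in L^1(S)$. Such solutions exist for all smooth data when $\nabla F$ is globally Lipschitz, and when $F$ is a quartic polynomial and $d\le3$.

Let $\Gamma=[0,T]\times\Gamma_0$ be a smooth compact timelike hypersurface that divides $M$ into $M_\pm=[0,T]\times S_\pm$. Let $r$ be the signed Lorentzian distance from $\Gamma$, positive in $M_+$. We take the product structure of $M$ to be adapted to $\Gamma$. This means that on a collar $\Gamma\times[-\delta,\delta]$, with coordinates $(y,r)=(t,y',r)$,
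\begin{equation}\label{eq:fermi}
g=\gamma_{ab}(y,r)\,\mathrm dy^a\mathrm dy^b+\mathrm dr^2 .
\end{equation}
This can always be arranged by bending the slices near $\Gamma$. In flat spacetime the initial slice stays flat if the wall starts at rest; see Appendix \ref{app:time}.

The limit system for $\Gamma$ and $u_\pm:M_\pm\to\Sigma_\pm$ is
\begin{subequations}\label{eq:limit}
\begin{align}
&\Box_gu_\pm\perp T_{u_\pm}\Sigma_\pm&&\text{in }M_\pm,\label{eq:wavemap}\\
&\text{the mean curvature of $\Gamma$ vanishes},\label{eq:minimal}\\
&(u_-,u_+)\in\CP&&\text{on }\Gamma,\label{eq:pair}\\
&(\pa_ru_-,-\pa_ru_+)\perp T_{(u_-,u_+)}\CP&&\text{on }\Gamma.\label{eq:trans}
\end{align}
\end{subequations}
The last two lines are Dirichlet conditions if $\CP$ is finite, and Neumann conditions if $\CP=\Sigma_-\times\Sigma_+$. In general they couple the two wave maps.

To describe the initial data, fix a smooth density $\mathrm dx$ on $S$ that is a product $\mathrm dy'\mathrm dr$ on the collar, and write $|\Gamma_0|=\int_{\Gamma_0}\mathrm dy'$. Fix a smooth function $\varrho>0$ on $S$ with $\varrho=1+r^2$ on the collar. Fix also $\theta\in C_c^\infty(\R^N;[0,1])$ with $\theta=0$ near $\Sigma_-$ and $\theta=1$ near $\Sigma_+$. Set
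\begin{align*}
\CH(f,\tilde f)&=\int_{S\setminus\Gamma_0}\varrho\big(-g^{00}\pa_tf\cdot\pa_t\tilde f+g^{ij}\pa_if\cdot\pa_j\tilde f\big)\ud x,\\
\CE_\ve(t)&=\frac12\CH(u_\ve,u_\ve)+\ve^{-2}\int_S\varrho F(u_\ve)\ud x,\\
b_\ve(y)&=\ve^{-1}\int_{-\delta}^\delta|r|\,\big|\theta(u_\ve(y,r))-\one_{r>0}\big|\ud r .
\end{align*}
The integrand of $\CH(f,f)$ is comparable to $|\pa f|^2$. The function $b_\ve$ measures the displacement of the wall from $\Gamma$.

\begin{Definition}\label{def:wp}
Let $u_0\in H^1(S\setminus\Gamma_0)$ take values in $\Sigma_\pm$ on $S_\pm$, and let $u_1\in L^2(S)$. Let $\CE_0$ be the value of $\frac12\CH(u,u)$ at $t=0$ for the Cauchy data $(u_0,u_1)$. A family of solutions is \emph{well prepared with limit data} $(u_0,u_1)$ if
\begin{gather*}
u_\ve(0)\to u_0,\qquad \pa_tu_\ve(0)\rightharpoonup u_1\qquad\text{in }L^2(S),\\
\CE_\ve(0)-\frac\sigma\ve|\Gamma_0|\to\CE_0,\qquad \int_{\Gamma_0}b_\ve(0,y')\ud y'\to0 .
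\end{gather*}
\end{Definition}

No rate of convergence and no bound on higher derivatives is required. Such data are constructed in Appendix \ref{app:data}. Our first result assumes no regularity of the limiting maps.

\begin{Theorem}\label{thm:compact}
Assume (H1)--(H3) and \eqref{eq:minimal}, and let $u_\ve$ be well prepared. Then, for small $\ve$,
\[
\sup_{0\le t\le T}\int_{\Gamma_0}\int_{-\delta}^\delta|r|\,|\theta(u_\ve)-\one_{r>0}|\ud r\ud y'\le C\ve .
\]
Every sequence $\ve\to0$ has a subsequence along which $u_\ve\to u$ in $C([0,T];L^2(S))$. The restrictions $u_\pm$ of the limit belong to $H^1(M_\pm;\Sigma_\pm)$ and satisfy \eqref{eq:pair} almost everywhere.

If $\Omega$ is a skew-symmetric matrix with $\nabla F(p)\cdot\Omega p\equiv0$, then the current $\Omega u\cdot\pa_\mu u$, computed in $M_\pm$, is divergence free in the interior of $M$, including across $\Gamma$.
\end{Theorem}

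The second result is the main one. A solution of \eqref{eq:limit} is called smooth if $u_\pm$ are smooth up to the boundary of $M_\pm$.

\begin{Theorem}\label{thm:main}
Assume (H1)--(H3), and let $(\Gamma,\bar u)$ be a smooth solution of \eqref{eq:limit} on $[0,T]$. Let $u_\ve$ be well prepared with limit data $(\bar u(0),\pa_t\bar u(0))$. Then $u_\ve\to\bar u$ in $C([0,T];L^2(S))$, and
\[
\int_0^T\!\!\int_S\Big\{|\pa_tu_\ve-\pa_t\bar u|^2+\bar r^2\big(|\pa u_\ve-\pa\bar u|^2+\ve^{-2}F(u_\ve)\big)\Big\}\ud x\ud t\to0 .
\]
Here $\bar r=|r|$ on the collar and $\bar r=\delta$ elsewhere.
\end{Theorem}

\begin{Corollary}\label{cor:matrix}
Both theorems apply to the matrix-valued wave equation
\[
\Box_g\A=\ve^{-2}(\A\A^{\mathrm T}\A-\A),\qquad \A\in\R^{n\times n}.
\]
The limit consists of wave maps $\A_\pm$ into the two components of $O(n)$. On $\Gamma$, conditions \eqref{eq:pair}--\eqref{eq:trans} read
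\[
\A_+=\A_-(\mathbf I-2\mathbf n\otimes\mathbf n)\ \text{ for a unit vector }\mathbf n,\qquad \pa_r\A_+=\pa_r\A_- .
\]
\end{Corollary}

\begin{Remark}
As in the parabolic theorem of \cite{FLWZ}, the smooth solution in Theorem \ref{thm:main} is assumed to be given. We do not develop a Cauchy theory for \eqref{eq:limit}; Appendix \ref{app:data} describes a large family of smooth solutions. Our proof gives no rate of convergence for the bulk fields.
\end{Remark}

\subsection{Main difficulties and key ideas}

The wall has energy of order $\ve^{-1}$ and the waves have energy of order one. Condition \eqref{eq:trans} belongs to the lower order. To see it, one must test \eqref{eq:main} with a field that moves the ends of the profile by an amount of order one. On a line normal to $\Gamma$, bounded excess energy allows the rescaled profile to be at distance $D\sim\ve^{1/2}$ from the minimal orbits. A general test field then produces an error $D/\ve$, which diverges. We need a field for which the error is $D^2/\ve$.

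\subsubsection{Quasi-minimal variations}
The key idea of \cite{FLWZ} is that the ends of a profile need not be forced to form a minimal pair. Their quasi-minimal connecting orbits follow the bulk solution at both ends, are exact minimal orbits on the interface, and leave a remainder of lower order. The construction uses the action of $O(n)$.

Our variations of profiles have a similar feature, and they need no group. We construct a vector field $U\mapsto X(U)$ on all profiles with the following properties.
\begin{itemize}
\item Along every minimal connecting orbit it is an exact Jacobi field.
\item In the two tails it is tangent to the wells, whether or not the ends of $U$ form a minimal pair.
\item It is Lipschitz in $L^2$, uniformly in the length of the line.
\end{itemize}
The first two properties give the quadratic bound (Theorem \ref{thm:cancel}). This bound plays the role that the cubic-null cancellation has in \cite{FLWZ}. The third property controls derivatives along $\Gamma$.

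The field has to be nonlocal, because the allowed motion of one end depends on the other end. The trace of the other end cannot be used directly, since the energy does not control its tangential derivatives. We replace it by an average over an interval whose length is the distance to the wall. The maximal function theorem then gives the Lipschitz bound.

\subsubsection{Removal of the defect}
For the a priori bounds we follow Jerrard \cite{J} in using normal coordinates and an energy with weight $1+r^2$. The weighted volume error $b_\ve$ is of the type used in \cite{J,FLS}. That bounded excess energy forces minimal pairs is known from \cite{LPW,Liu}.

These bounds give only weak convergence of the derivatives. We collect all energy lost in the limit into one function $\CDf(t)\ge0$. The limit satisfies an energy inequality and a weak form of \eqref{eq:limit}, both with errors bounded by $\CDf$. We then adapt Struwe's weak--strong uniqueness argument for wave maps \cite{St}, keeping the defect in the relative energy as in \cite{BDS}. No asymptotic expansion is needed.

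\subsection{Notations}
\begin{itemize}
\item Greek indices are spacetime indices, $i,j$ are spatial indices, and the indices $a,b$ are tangential to $\Gamma$. We write $\pa u$ for the spacetime derivative. For limiting maps it is computed separately in $M_\pm$.
\item The volume form of $g$ is $J\ud t\ud x$. Thus \eqref{eq:minimal} means $\pa_rJ=0$ on $\Gamma$.
\item $P_\pm\in C_c^\infty(\R^N;\R^{N\times N})$ is the orthogonal projection onto $T_p\Sigma_\pm$ at $p\in\Sigma_\pm$, and vanishes near $\Sigma_\mp$. We put $P=P_-+P_+$.
\item $\Pi\in C_c^\infty(\R^{2N};\R^{2N\times2N})$ is the orthogonal projection onto $T\CP$ at points of $\CP$. The two components of $\omega\in\R^N\times\R^N$ are $\omega_\pm$.
\item $I_R=(-R,R)$, and $\mathfrak M$ is the Hardy--Littlewood maximal operator on $\R$.
\end{itemize}
By (H1), $F\ge c\dist^2(\cdot,\Sigma)$ and $|\nabla F|\le C(F^{1/2}+F)$. Near $\Sigma$, the quantities $F$, $|\nabla F|^2$ and $\dist^2(\cdot,\Sigma)$ are comparable. Since $\nabla^2F\,P_\pm=0$ on $\Sigma$, we also have
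\begin{equation}\label{eq:tangent}
|P_\pm(p)^{\mathrm T}\nabla F(p)|\le C\dist^2(p,\Sigma),\qquad |\nabla^2F(p)P_\pm(p)|\le C\dist(p,\Sigma).
\end{equation}

\section{Minimal connecting orbits and coercive estimates}\label{sec:orbits}

For a profile $U$ on $I=I_R$, or a minimal orbit on $I=\R$, define its center by
\[
\tau(U)=\int_I\big(\one_{z>0}-\theta(U)\big)\ud z .
\]
After a smooth change of parametrization in (H2), we may assume $\tau(q_m)=0$. Put
\[
\CQ=\{q_m(\cdot+s):m\in\CM,\ |s|\le1\},\qquad \CO=\{q_m(z):m\in\CM,\ z\in\R\}.
\]
A minimal orbit never meets $\Sigma$, since there $q'=0$ and the orbit would be constant. Choose $\beta\in C_c^\infty(\R^N\setminus\Sigma;[0,1])$ equal to $1$ near $\supp\nabla\theta$ and near $\{q(0):q\in\CQ\}$.

Choose small tubular neighborhoods $\CN_\pm$ of $\Sigma_\pm$ on which $\beta=0$, $\theta$ is constant and $F\le C|\nabla F|^2$. Finally, fix $Z_1\ge1$ such that $q(z)$ lies in a fixed compact subset of $\CN_\pm$ for all $q\in\CQ$ and $\pm z\ge Z_1$.

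\subsection{The linearized operator}
For $q\in\CQ$ and $0<L\le\infty$, set
\begin{align*}
Q_L(v)&=\int_{-L}^L\big(|v'|^2+\nabla^2F(q)v\cdot v\big)\ud z,\\
[v]_L^2&=|v(0)|^2+\int_{-L}^L\big(|v'|^2+|\nabla^2F(q)v|^2\big)\ud z .
\end{align*}

\begin{Lemma}\label{lem:linear}
(a) The map $(m,z)\mapsto q_m(z)$ embeds $\CM\times\R$ as a closed submanifold $\CO$ of $\R^N\setminus\Sigma$.

(b) There are $L_0,c>0$ such that $Q_L(v)\ge c[v]_L^2$ whenever $q\in\CQ$, $L_0\le L<\infty$ and $v(0)\perp T_{q(0)}\CO$.
\end{Lemma}

\begin{proof}
Let $H(z)=\nabla^2F(q(\pm\infty))$ for $\pm z>0$. Then $\nabla^2F(q)-H=O(e^{-\alpha|z|})$, and $Hv\cdot v$ is comparable to $|Hv|^2$. Moreover,
\begin{equation}\label{eq:growth}
|v(z)|^2\le C(1+|z|)[v]_L^2\qquad\text{for }|z|\le L .
\end{equation}
Hence $Q_\infty$ is continuous for the norm $[\,\cdot\,]_\infty$. If this norm is finite, then $|v(z)|^2=o(|z|)$. Cutting off on $L<|z|<2L$ shows that compactly supported functions are dense. By minimality of $q$, it follows that $Q_\infty\ge0$.

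Suppose $[v]_\infty<\infty$ and $Q_\infty(v)=0$. Then $v$ minimizes $Q_\infty$, so it solves \eqref{eq:jacobi}. On each half-line, its component in the range of $H$ belongs to $H^1$. Its component in $\ker H$ has a square integrable derivative and an exponentially decaying second derivative. Thus $v$ is bounded, and is a Jacobi field.

(a) Suppose a Jacobi field $j$ vanishes at $z_0$. By (H2), $j'$ and $j''$ decay exponentially. So $j\one_{z>z_0}$ has finite norm, and integration by parts gives $Q_\infty(j\one_{z>z_0})=0$. This function then solves \eqref{eq:jacobi} on $\R$, which forces $j=0$. By (H2), our map is an immersion, and $T_{q(z)}\CO$ consists of the values $j(z)$ of Jacobi fields.

If two minimal orbits agree at $z_0$, exchange their halves. The two new paths have total energy $2\sigma$, so both are minimal and hence smooth. The original orbits therefore have the same derivative at $z_0$, and coincide. This proves injectivity. The map is proper into $\R^N\setminus\Sigma$, because $q_m(z)$ approaches $\Sigma$ uniformly as $|z|\to\infty$.

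(b) Otherwise there are $q_k\to q$ in $\CQ$, $L_k\to\infty$ and admissible $v_k$ with $[v_k]_{L_k}=1$ and $\limsup Q_{L_k}(v_k)\le0$. Along a subsequence, $v_k\to v$ locally uniformly and weakly in $H^1_{\rm loc}$. Write
\[
Q_{L_k}(v_k)=\int\big(|v_k'|^2+H_kv_k\cdot v_k\big)+\int\big(\nabla^2F(q_k)-H_k\big)v_k\cdot v_k .
\]
The first integral is lower semicontinuous, and the second converges by \eqref{eq:growth}. Thus $Q_\infty(v)\le0$, and $v$ is a Jacobi field. Since $v(0)\perp T_{q(0)}\CO$, part (a) gives $v=0$. The second integral then tends to zero, and so does the first. This implies $[v_k]_{L_k}\to0$, a contradiction.
\end{proof}

\subsection{Almost minimal profiles}
We call $U\in H^1(I_R;\R^N)$ \emph{good} if
\begin{equation}\label{eq:good}
E(U;I_R)\le\sigma+c_0,\qquad\int_{I_R}|z|\,|\theta(U)-\one_{z>0}|\ud z\le c_0R^2 .
\end{equation}
The constant $c_0\in(0,1)$ is fixed in the next proposition. For $R\ge1$, good profiles are uniformly bounded, since $\dist(U,\Sigma)$ is bounded in $H^1(I_R)$.

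\begin{Proposition}\label{prop:coercive}
There are $c_0,R_0,Z_0>0$ such that every good profile with $R\ge R_0$ has $|\tau(U)|\le R/100$. After translating $U$ so that its center is $0$, the following hold.
\begin{itemize}
\item[(i)] $U(z)\in\CN_\pm$ for $\pm z\ge Z_1$.
\item[(ii)] There is $q\in\CQ$ such that, with $v=U-q$ and
\[
D_Z^2=|v(0)|^2+\int_{-Z}^Z\big(|v'|^2+|\nabla F(U)-\nabla F(q)|^2\big)\ud z,
\]
we have, for $Z_0\le Z\le R/2$,
\begin{equation}\label{eq:coercive}
E(U;I_Z)-\sigma\ge cD_Z^2-Ce^{-\alpha Z/2}.
\end{equation}
\end{itemize}
The constants can be chosen so that $D_{R/2}+e^{-\alpha Z_0/4}$ is below any given positive number.
\end{Proposition}

\begin{proof}
\emph{Step 1: compactness.} Let $U_k$ satisfy \eqref{eq:good} with $R_k\to\infty$ and with $c_k\to0$ in place of $c_0$. Choose $\eta_k\to0$ with $c_k/\eta_k^2\to0$ and $\eta_kR_k\to\infty$. In $(\eta_kR_k,2\eta_kR_k)$, the set where $\theta(U_k)<1/2$ has measure $o(\eta_kR_k)$. Since $\int F(U_k)$ is bounded, this interval contains a point $z_k^+$ with $\dist(U_k(z_k^+),\Sigma_+)\to0$. We find $z_k^-$ in the same way.

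Choose $z_k\in(z_k^-,z_k^+)$ with $\dist_F(U_k(z_k),\Sigma_-)=\sigma/2$. A subsequence of $U_k(z_k+\cdot)$ converges locally uniformly to a map $\tilde q$ with $E(\tilde q;\R)\le\sigma$. At each end, $\tilde q$ approaches one of the wells. If it approached $\Sigma_-$ at $+\infty$ or $\Sigma_+$ at $-\infty$, the weighted length of $U_k$ would be at least $2\sigma-o(1)$. Hence $\tilde q$ is a minimal connecting orbit.

No energy is lost in this limit. So the convergence is strong in $H^1_{\rm loc}$, and
\[
\lim_{L\to\infty}\limsup_kE\big(U_k;\{|z-z_k|>L\}\big)=0 .
\]
The energy of a tail controls both $\sup\dist^2(U_k,\Sigma)$ and $\int(|U_k'|^2+|\nabla F(U_k)|^2)$ on that tail. In particular, $\tau(U_k)-z_k\to\tau(\tilde q)$. Thus $\tau(U_k)=o(R_k)$, the centered profiles converge to some $q_m$, and (i) holds for large $k$.

Now center $U_k$, and choose $q\in\CQ$ so that $q(0)$ is a nearest point of $\CO$ to $U_k(0)$. This is possible by Lemma \ref{lem:linear}(a), and these orbits converge to $q_m$. Then $v(0)\perp T_{q(0)}\CO$ and $D_{R_k/2}\to0$. By contradiction, we obtain all assertions except \eqref{eq:coercive}, together with this orthogonality.

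\emph{Step 2: the quadratic bound.} Put
\[
D=D_Z+e^{-\alpha Z/4},\qquad L=\frac4\alpha\log\frac1D\le Z .
\]
We may assume $D$ is so small that $L\ge\max(L_0,Z_1)$. We have $e^{-\alpha L}=D^4$, and $|v|\le CL^{1/2}D$ on $I_L$. Expand the energy on $I_L$ around $q$. The linear term is the boundary term $q'\cdot v|_{-L}^L$. By Lemma \ref{lem:linear}(b),
\[
E(U;I_L)=\sigma+\tfrac12Q_L(v)+O(L^{5/2}D^3)\ge\sigma+cD_L^2-CL^3D^3 .
\]
On $L<|z|<Z$, the bound $|\nabla F(U)|^2\le CF(U)$ gives
\[
\tfrac12|U'|^2+F(U)\ge c\big(|v'|^2+|\nabla F(U)-\nabla F(q)|^2\big)-Ce^{-2\alpha|z|}.
\]
Adding the two estimates yields $E(U;I_Z)-\sigma\ge cD_Z^2-CL^3D^3$. Since $L^3D\to0$ as $D\to0$, this proves \eqref{eq:coercive}.
\end{proof}

\section{Quasi-minimal variations}\label{sec:variation}

\subsection{Construction}
Fix $k\in C_c^\infty((1,2))$ with $k\ge0$ and $\int k=1$. Fix $\chi\in C_c^\infty(\R^N;\R^N)$ equal to the identity on a ball that contains in its interior all values of good profiles and of minimal orbits. For a profile $U$ on $I$, with $\tau=\tau(U)$, define
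\begin{gather*}
w=1+\int_I\beta(U)^2\ud z,\qquad \rho(z)=\big(w^2+(z-\tau)^2\big)^{1/2},\\
A_\pm(U)(z)=\int k(s)\,\chi\big(U(\tau\pm s\rho(z))\big)\ud s .
\end{gather*}
Here $\chi(U)$ is extended by zero outside $I$. The number $w$ is the width of the transition. The pair $A(U)=(A_-(U),A_+(U))$ records the two ends of $U$ at the scale $\rho(z)$. For $p\in\R^N$ and $A,\omega\in\R^{2N}$, put
\[
\Phi(p,A)\omega=P_-(p)\big(\Pi(A)\omega\big)_-+P_+(p)\big(\Pi(A)\omega\big)_+ .
\]

The field $\Phi(U,A(U))\omega$ has the right behavior in the tails. We now correct it in the layer. By (H3), there is $\mu(m,\omega)\in T_m\CM$, smooth in $m$ and linear in $\omega$, that is mapped to $\Pi(p_-(m),p_+(m))\omega$ by the differential of $(p_-,p_+)$. Let
\[
j_{m,\omega}=\pa_mq_m\,\mu(m,\omega),\qquad \xi_m(z)\omega=j_{m,\omega}(z)-\Phi\big(q_m(z),A(q_m)(z)\big)\omega .
\]
The two terms on the right have the same limits at $\pm\infty$. By (H2), the matrix $\xi_m(z)$ and its derivatives in $(m,z)$ are $O(e^{-\alpha|z|})$.

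Take $\varphi\in C_c^\infty((-1,1))$ with $\int\varphi=1$, and define
\[
K(q_m(s),z)=\varphi(s)\,\xi_m(s+z).
\]
By Lemma \ref{lem:linear}(a), this is a smooth function on $\CO\times\R$. Using a tubular neighborhood and a cutoff, extend it to $\R^N\times\R$ so that $K(p,\cdot)=0$ unless $\beta(p)=1$, and
\begin{equation}\label{eq:kernel}
|\pa_p^i\pa_z^lK(p,z)|\le Ce^{-\alpha|z|},\qquad i,l\in\{0,1\}.
\end{equation}
The \emph{quasi-minimal variation} of $U$ in the direction $\omega$ is
\begin{equation}\label{eq:X}
\begin{split}
X_\omega(U)&=\Phi(U,A(U))\omega+\Xi(U),\\
\Xi(U)(z)&=\int_IK(U(s),z-s)\,\omega\ud s .
\end{split}
\end{equation}
By construction, $\Xi(q_m)=\xi_m\omega$. On minimal orbits, \eqref{eq:X} commutes with translations. Therefore
\begin{equation}\label{eq:exact}
X_\omega\big(q_m(\cdot+s)\big)=j_{m,\omega}(\cdot+s)\quad\text{is a Jacobi field.}
\end{equation}

To follow the bulk solution away from the wall, we add a term $P(U)Y$ with $Y\in H^1(I_R;\R^N)$. For the rest of this section we write
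\[
X=X_\omega(U)+P(U)Y .
\]
Constants may depend on an upper bound for $|\omega|+\|Y\|_{L^\infty}+\|Y'\|_{L^2}$. They do not depend on $R$ or $U$.

\subsection{Bounds for arbitrary profiles}

\begin{Lemma}\label{lem:rough}
The map $X_\omega$ is Lipschitz and G\^ateaux differentiable on $L^2(I_R)$, with
\begin{equation}\label{eq:lip}
|X_\omega(U)|\le C,\qquad\|\mathrm dX_\omega(U)\dot U\|_{L^2}\le C\|\dot U\|_{L^2}.
\end{equation}
For every $U\in H^1(I_R)$,
\begin{equation}\label{eq:rough}
\int_{I_R}\big(|X'|^2+|\nabla F(U)\cdot X|\big)\ud z\le C\big(1+E(U;I_R)\big).
\end{equation}
\end{Lemma}

\begin{proof}
The points $\tau\pm s\rho(z)$, $1<s<2$, fill an interval of length $\rho(z)$ within distance $3\rho(z)$ of $z$. Hence, for any function $f$,
\begin{equation}\label{eq:max}
\int k(s)\,|f(\tau\pm s\rho(z))|\ud s\le C\,\mathfrak Mf(z).
\end{equation}
Write $A_\pm=\rho^{-1}\int k(\pm(x-\tau)/\rho)\chi(U(x))\ud x$. Since $\chi$ is bounded, the partial derivatives of this expression in $\tau$ and $\rho$ are $O(1/\rho)$. Also $\|1/\rho\|_{L^2}^2\le\pi/w$.

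Since $|\nabla\theta|\le C\beta$, a variation $\dot U$ produces $|\dot\tau|+|\dot w|\le Cw^{1/2}\|\dot U\|_{L^2}$. Consequently,
\[
|\dot A|\le C\,\mathfrak M\dot U+Cw^{1/2}\rho^{-1}\|\dot U\|_{L^2},\qquad |A'|\le C\rho^{-1}.
\]
Thus $\|\dot A\|_{L^2}\le C\|\dot U\|_{L^2}$ and $\|A'\|_{L^2}\le C$. By \eqref{eq:kernel} and Young's convolution inequality,
\[
|\Xi|\le C,\qquad\|\dot\Xi\|_{L^2}\le C\|\dot U\|_{L^2},\qquad\|\Xi\|_{H^1}^2\le C\int\beta(U)^2\le CE(U;I_R).
\]
This proves \eqref{eq:lip} and the bound on $X'$. Finally, \eqref{eq:tangent} gives
\[
|\nabla F(U)\cdot X|\le CF(U)+CF(U)^{1/2}|\Xi|,
\]
which completes the proof of \eqref{eq:rough}.
\end{proof}

\subsection{Cancellation of the linear terms}
We enlarge $Z_0$ so that $Z_0\ge2(1+2Z_1)$.

\begin{Theorem}\label{thm:cancel}
Let $U$ be good, with $R\ge R_0$, and translate $U$ and $Y$ so that the center is $0$. For $Z_0\le Z\le R/6$,
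\begin{multline}\label{eq:cancel}
\Big|\int_{-Z}^Z\big(U'\cdot X'+\nabla F(U)\cdot X\big)\ud z\Big|\\
\le C\Big(D_{3Z}^2+e^{-\alpha Z/2}+|Y(0)|^2+\int_{-Z}^Z|Y'|^2\ud z\Big).
\end{multline}
\end{Theorem}

\begin{proof}
Let $q$ and $v$ be as in Proposition \ref{prop:coercive}. Put $j=X_\omega(q)$ and
\[
D=D_{3Z}+e^{-\alpha Z/4},\qquad \tilde D=D+|Y(0)|+\|Y'\|_{L^2(I_Z)},\qquad L=\frac4\alpha\log\frac1D .
\]
As before, $Z_1\le L\le Z$. We group the parameters as $B=(A(U),Y)$ and $B_q=(A(q),0)$, and write $\tilde\Phi(p,A,Y)=\Phi(p,A)\omega+P(p)Y$. Then
\[
X=\tilde\Phi(U,B)+\Xi(U),\qquad j=\tilde\Phi(q,B_q)+\Xi(q).
\]

\emph{Step 1: comparison of $X$ and $j$.} We have $|v|\le CD(1+|z|)^{1/2}$ on $I_{3Z}$. For both $U$ and $q$, the integrands defining $\tau$, $w$ and $\Xi$ vanish outside $I_{Z_1}$. Hence $w\le1+2Z_1$, and
\begin{equation}\label{eq:xidiff}
\begin{gathered}
|\tau(U)-\tau(q)|+|w(U)-w(q)|\le CD,\\
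|\pa_z^l\Xi(q)|\le Ce^{-\alpha|z|},\qquad|\pa_z^l(\Xi(U)-\Xi(q))|\le CDe^{-\alpha|z|},\qquad l=0,1 .
\end{gathered}
\end{equation}
For $|z|\le Z$, the averages $A_\pm(U)(z)$ involve only points of $I_{3Z}$. With $\rho_q$ the function $\rho$ associated with $q$,
\[
A_\pm(U)-A_\pm(q)=\int k(s)v(\pm s\rho)\ud s+\int k(s)\big(q(\pm s\rho)-q(\tau(q)\pm s\rho_q)\big)\ud s .
\]
The second integral and its derivative are $O(De^{-\alpha|z|})$. By \eqref{eq:max}, the derivative of the first is at most $C\,\mathfrak M(v'\one_{I_{3Z}})$. Thus
\begin{equation}\label{eq:Bdiff}
|B-B_q|\le C\tilde D(1+|z|)^{1/2},\qquad\|B'-B_q'\|_{L^2(I_Z)}\le C\tilde D .
\end{equation}
Since $q'$ and $B_q'$ decay exponentially, the chain rule gives
\[
|X'-j'|\le C\big(|v'|+|B'-B_q'|\big)+Ce^{-\alpha|z|}\big(|v|+|B-B_q|+D\big).
\]
We conclude that
\begin{equation}\label{eq:Xdiff}
\|X'-j'\|_{L^2(I_Z)}\le C\tilde D .
\end{equation}

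\emph{Step 2: the tails.} On $L<|z|<Z$, the functions $q'$, $j'$, $\nabla F(q)$ and $\Xi(U)$ are $O(e^{-\alpha|z|})$, and $F(U)\le C|\nabla F(U)|^2$. By \eqref{eq:Xdiff} and the definition of $D$, the functions $U'$, $X'$ and $F(U)^{1/2}$ have $L^2$ norm at most $C\tilde D$ there. In view of \eqref{eq:tangent}, the tails contribute $O(\tilde D^2)$ to \eqref{eq:cancel}.

\emph{Step 3: the interval $I_L$.} The equation for $q$ and the identity \eqref{eq:exact} give
\begin{align*}
\int_{-L}^L\big(q'\cdot X'+\nabla F(q)\cdot X\big)&=q'\cdot X\big|_{-L}^L=O(D^4),\\
\int_{-L}^L\big(v'\cdot j'+\nabla^2F(q)v\cdot j\big)&=v\cdot j'\big|_{-L}^L=O(D^4).
\end{align*}
After subtracting these two integrals, we are left with
\[
\int_{-L}^Lv'\cdot(X'-j')+\int_{-L}^L\Big(\big(\nabla F(U)-\nabla F(q)\big)\cdot X-\nabla^2F(q)v\cdot j\Big).
\]
The first integral is $O(\tilde D^2)$ by \eqref{eq:Xdiff}. The second integrand is the sum of
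\begin{align*}
T_1&=\big(\nabla F(U)-\nabla F(q)\big)\cdot\Xi(U)-\nabla^2F(q)v\cdot\Xi(q),\\
T_2&=\nabla^2F(q)v\cdot\big(\tilde\Phi(q,B)-\tilde\Phi(q,B_q)\big),\\
T_3&=\Psi(q,v,B),
\end{align*}
where
\[
\Psi(p,v,B)=\big(\nabla F(p+v)-\nabla F(p)\big)\cdot\tilde\Phi(p+v,B)-\nabla^2F(p)v\cdot\tilde\Phi(p,B).
\]
By \eqref{eq:xidiff}, \eqref{eq:Bdiff} and the second bound in \eqref{eq:tangent},
\[
|T_1|+|T_2|\le C\tilde D^2(1+|z|)e^{-\alpha|z|}.
\]
For every $p$, the function $\Psi$ vanishes to second order at $v=0$. Taking $p=q(\pm\infty)$ for $\pm z>0$, we get
\[
|T_3-\Psi(p,v,B)|\le Ce^{-\alpha|z|}|v|^2 .
\]
Since $p\in\Sigma$, we have $\Psi(p,v,B)=\nabla F(p+v)\cdot\tilde\Phi(p+v,B)$. The first bound in \eqref{eq:tangent} gives
\begin{align*}
|\Psi(p,v,B)|&\le C\dist^2(p+v,\Sigma)\le C\big(|\nabla^2F(p)v|^2+|v|^4\big)\\
&\le C\big(|\nabla F(U)-\nabla F(q)|^2+e^{-2\alpha|z|}|v|^2+|v|^4\big).
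\end{align*}
Therefore $\int_{-L}^L|T_3|\le C(D^2+L^3D^4)\le CD^2$. This proves \eqref{eq:cancel}.
\end{proof}

\section{Uniform energy estimates}\label{sec:energy}

From now on, $\Gamma$ satisfies \eqref{eq:minimal}, the family $u_\ve$ is well prepared, and $\ve$ is small.

\subsection{The energy identity}
Put $a=\varrho/J$. Define symmetric bilinear forms, depending on $t$, by
\begin{align*}
\CB(f,f)&=\int_{S\setminus\Gamma_0}Jg^{\mu\nu}\pa_\mu f\cdot\pa_\nu f\ud x,\\
\CR(f,f)&=\int_{S\setminus\Gamma_0}\big(\varrho\,\pa_tg^{\mu\nu}\,\pa_\mu f\cdot\pa_\nu f-2Jg^{\mu\nu}\pa_\nu a\,\pa_\mu f\cdot\pa_tf\big)\ud x .
\end{align*}
We also apply $\CH$ and $\CR$ to covector fields, in place of $\pa f$. Throughout, $\psi$ denotes a nonnegative function in $C^1([0,T])$ with $\psi(T)=0$. For $f$ of class $H^2$ on each side of $\Gamma$, integration by parts in $t$ gives
\begin{multline}\label{eq:multiplier}
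2\int_0^T\CB(f,\psi a\pa_tf)\ud t=-\int_0^T\big(\psi'\CH(f,f)+\psi\CR(f,f)\big)\ud t\\
-\psi(0)\int_S\varrho g^{\mu\nu}\pa_\mu f\cdot\pa_\nu f\big|_{t=0}\ud x .
\end{multline}
Test \eqref{eq:main} with $\psi a\pa_tu_\ve$. Since $aJ=\varrho$ is independent of $t$, we obtain
\begin{equation}\label{eq:energy}
\frac{\mathrm d}{\mathrm dt}\CE_\ve=\frac12\CR(u_\ve,u_\ve).
\end{equation}
By \eqref{eq:fermi}, the only term of $\CR$ that contains $\pa_rf$ on the collar is $-2J\pa_ra\,\pa_rf\cdot\pa_tf$. By \eqref{eq:minimal},
\begin{equation}\label{eq:J}
J(y,r)=J(y,0)+O(r^2),\qquad\pa_ra=O(|r|).
\end{equation}

\subsection{Separation of the wall energy}
For $y\in\Gamma$, put
\begin{gather*}
U_y(z)=u_\ve(y,\ve z),\qquad R=\delta/\ve,\qquad Z=\ve^{-1/4},\qquad h(y)=\ve\tau(U_y),\\
e_\ve=\tfrac12|\pa_ru_\ve|^2+\ve^{-2}F(u_\ve).
\end{gather*}
We call $y$ good if $U_y$ is good, and bad otherwise. The \emph{core} of the line through $y$ is
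\[
C_y=(h-\ve Z,h+\ve Z)\ \text{ if $y$ is good},\qquad C_y=(-\delta,\delta)\ \text{ if $y$ is bad}.
\]
Let $\CC\subset M$ be the union of the cores, and $\CC_t$ its time slice. With $\Lambda=(\sigma+1)/(c_0\delta^2)$, set
\[
\kappa_\ve(y)=\int_{C_y}e_\ve\ud r-\frac\sigma\ve+2\Lambda b_\ve(y)+\ve .
\]
Then
\begin{align}
\kappa_\ve&\ge c\big(b_\ve+\ve^{-1}D_Z^2+\ve^{-1}h^2\big)&&\text{if $y$ is good},\label{eq:kgood}\\
\kappa_\ve&\ge c\Big(b_\ve+\ve^{-1}+\int_{-\delta}^\delta e_\ve\ud r\Big)&&\text{if $y$ is bad}.\label{eq:kbad}
\end{align}
For \eqref{eq:kgood}, use \eqref{eq:coercive} and the bound $h^2\le C(\ve b_\ve+\ve^2)$. The latter follows from Proposition \ref{prop:coercive}(i): if $|h|>2Z_1\ve$, then $|\theta(u_\ve)-\one_{r>0}|=1$ between $0$ and $h/2$. For \eqref{eq:kbad}, note that a bad line has either $\int e_\ve\ud r>(\sigma+c_0)/\ve$ or $\Lambda b_\ve>(\sigma+1)/\ve$.

Let $G_\ve$ be the field $\pa u_\ve$ with its $r$-component replaced by zero on $\CC$. Define
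\[
\CK_\ve(t)=\int_{\Gamma_0}\kappa_\ve\ud y'+\int_{\CC_t}r^2e_\ve\ud x+\ve^{-2}\int_{S\setminus\CC_t}\varrho F(u_\ve)\ud x\ge0 .
\]
By \eqref{eq:fermi} and the choice of $\varrho$,
\begin{equation}\label{eq:split}
\tfrac12\CH(G_\ve,G_\ve)+\CK_\ve=\CE_\ve+\Big(\ve-\frac\sigma\ve\Big)|\Gamma_0|+2\Lambda\int_{\Gamma_0}b_\ve\ud y' .
\end{equation}
At $t=0$, the right side tends to $\CE_0$.

On the collar, $\nabla\theta(u_\ve)$ vanishes outside $\CC$. Since $|\nabla\theta|\le CF^{1/2}$,
\[
|\pa_tb_\ve|\le C\int_{C_y}\big(r^2e_\ve+|\pa_tu_\ve|^2\big)\ud r .
\]
By \eqref{eq:J}, the integral of this bound over $\Gamma_0$ also controls $\CR(u_\ve,u_\ve)-\CR(G_\ve,G_\ve)$. From \eqref{eq:energy} and \eqref{eq:split}, we get
\begin{equation}\label{eq:ode}
\frac{\mathrm d}{\mathrm dt}\Big(\tfrac12\CH(G_\ve,G_\ve)+\CK_\ve\Big)\le\tfrac12\CR(G_\ve,G_\ve)+C\CK_\ve+C\int_{\CC_t}|\pa_tu_\ve|^2\ud x .
\end{equation}
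Gronwall's inequality gives
\begin{equation}\label{eq:apriori}
\sup_{0\le t\le T}\big(\|G_\ve(t)\|_{L^2(S)}^2+\CK_\ve(t)\big)\le C .
\end{equation}
At each time, the bad points of $\Gamma_0$ therefore have measure $O(\ve)$, and the integral of $h^2$ over the good points is $O(\ve)$. In particular, $|\CC_t|\le C\ve^{3/4}$.

\subsection{Proof of Theorem \ref{thm:compact}}
The stated estimate follows from \eqref{eq:kgood}, \eqref{eq:kbad} and \eqref{eq:apriori}.

\emph{Compactness.} By \eqref{eq:apriori}, $\pa_tu_\ve$ and $\bar r\,\pa u_\ve$ are bounded in $L^\infty(0,T;L^2(S))$. Also $\int_S\dist^2(u_\ve,\Sigma)\ud x\le C\ve$. The theorems of Rellich and Arzel\`a--Ascoli give a subsequence with $u_\ve\to u$ in $C([0,T];L^2(S))$ and $u\in\Sigma$ almost everywhere.

Away from $\Gamma$, the difference $\pa u_\ve-G_\ve$ is bounded in $L^2$ and supported on a set of vanishing measure. Hence
\begin{equation}\label{eq:weak}
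G_\ve\overset{*}{\rightharpoonup}\pa u\quad\text{in }L^\infty(0,T;L^2(S)),
\end{equation}
and $u_\pm\in H^1(M_\pm)$. The function $\theta(u)$ belongs to $H^1(M_\pm)$ and takes only the values $0$ and $1$, so it is constant on each component. Each component meets the collar, where $\theta(u)=\one_{r>0}$. Thus $u_\pm\in\Sigma_\pm$.

\emph{Minimal pairs.} Fix $0<\eta<\delta/10$. On a good line with $|h|<\eta/2$, Proposition \ref{prop:coercive} and the bound $|v(z)|^2\le C(1+|z|)D_{R/2}^2$ give
\[
\dist^2\big((u_\ve(y,-\eta),u_\ve(y,\eta)),\CP\big)\le C\eta\,\ve^{-1}D_{R/2}^2+o(1).
\]
By \eqref{eq:coercive} and \eqref{eq:apriori}, the integral of $\ve^{-1}D_{R/2}^2$ over the good lines is bounded. The excluded lines have measure tending to zero. The traces on $\{r=\pm\eta\}$ converge in $L^2$, so
\[
\int_\Gamma\dist^2\big((u(y,-\eta),u(y,\eta)),\CP\big)\ud y\le C\eta .
\]
Letting $\eta\to0$ proves \eqref{eq:pair}.

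\emph{Conserved currents.} As in \cite{Sh}, the current $\Omega u_\ve\cdot\pa u_\ve$ is divergence free. By \eqref{eq:weak}, $\Omega u_\ve\cdot G_\ve\to\Omega u\cdot\pa u$ in distributions. It remains to show that $\Omega u_\ve\cdot\pa_ru_\ve\,\one_\CC\to0$ in $L^1$.

Along a minimal orbit, $\Omega q\cdot q'$ is constant and tends to zero, so it vanishes. A good core therefore contributes at most
\[
C\int_{-Z}^Z\big(|v'|+|q'||v|\big)\ud z\le CZ^{1/2}D_Z .
\]
By \eqref{eq:kgood}, the integral of this over the good lines is $O(\ve^{3/8})$. By \eqref{eq:kbad}, the bad lines contribute at most $C\|u_\ve\|_{L^2(\CC)}$, which tends to zero. \qed

\subsection{The defect}
Passing to a further subsequence, we may assume
\[
\CDf_\ve:=\tfrac12\CH(G_\ve-\pa u,G_\ve-\pa u)+\CK_\ve\overset{*}{\rightharpoonup}\CDf\ge0\quad\text{in }L^\infty(0,T).
\]
By \eqref{eq:weak}, the left side of \eqref{eq:split} converges weakly-$*$ to $\frac12\CH(u,u)+\CDf$. Likewise,
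\[
\limsup_{\ve\to0}\int_0^T\psi\,\CR(G_\ve,G_\ve)\ud t\le\int_0^T\psi\big(\CR(u,u)+C\CDf\big)\ud t .
\]
The last integral in \eqref{eq:ode} is at most $C\CDf_\ve+2\int_{\CC_t}|\pa_tu|^2$, and $|\CC|\to0$. Multiplying \eqref{eq:ode} by $\psi$ and passing to the limit, we obtain
\begin{equation}\label{eq:limitenergy}
-\int_0^T\psi'\Big(\tfrac12\CH(u,u)+\CDf\Big)\ud t\le\psi(0)\CE_0+\int_0^T\psi\Big(\tfrac12\CR(u,u)+C\CDf\Big)\ud t .
\end{equation}

\section{The transmission condition}\label{sec:transmission}

For a field $V$ of class $H^1$ on each side of $\Gamma$, with $V(T)=0$, put
\[
\CW_u(V)=\int_0^T\CB(u,V)\ud t+\int_SJg^{0\nu}\pa_\nu u\cdot V\big|_{t=0}\ud x .
\]
In the last term, $\pa u$ is given by the data $(u_0,u_1)$. For smooth $u$, equations \eqref{eq:wavemap} and \eqref{eq:trans} say that $\CW_u(V)=0$ whenever $V$ is tangent to $\Sigma$ and its pair of traces is tangent to $\CP$. We prove this for the limit $u$, up to the defect, for a sufficiently large class of such fields.

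Fix $\zeta\in C_c^\infty((-\delta/4,\delta/4))$ with $\zeta=1$ on $[-\delta/8,\delta/8]$. Let $\omega\in C^1(\Gamma;\R^{2N})$, and let $Y:M\to\R^N$ be Lipschitz with $Y=0$ on $\Gamma$. Define
\begin{equation}\label{eq:Xlimit}
\begin{split}
X[u]&=\zeta(r)\,\Phi(u,A[u])\,\omega(y)+P(u)Y,\\
A_\pm[u](y,r)&=\int k(s)\,u(y,\pm s|r|)\ud s .
\end{split}
\end{equation}
Then $X[u]\in T_u\Sigma$. By \eqref{eq:pair}, its pair of traces on $\Gamma$ is $\Pi(u_-,u_+)\omega$, which is tangent to $\CP$.

\begin{Proposition}\label{prop:weak}
There is a constant $C$, depending on $\omega$ and $Y$ but not on $\psi$, such that
\[
|\CW_u(\psi X[u])|\le C\int_0^T\psi\,\CDf\ud t .
\]
\end{Proposition}

\begin{proof}
Put
\[
X_\ve=\zeta(r)\,X_{\omega(y)}(U_y)(r/\ve)+P(u_\ve)Y .
\]
By Lemma \ref{lem:rough}, this field is uniformly bounded and belongs to $H^1(M)$. Let $\tilde G_\ve$ be $\pa X_\ve$ with its $r$-component replaced by zero on $\CC$. Test \eqref{eq:main} with $\psi X_\ve$. By \eqref{eq:fermi}, this gives $I_1+I_2+I_3+I_4=0$, where
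\begin{align*}
I_1&=\int_M\psi'Jg^{0\nu}G_{\ve,\nu}\cdot X_\ve+\psi(0)\int_SJg^{0\nu}G_{\ve,\nu}\cdot X_\ve\big|_{t=0},\\
I_2&=\int_M\psi Jg^{\mu\nu}G_{\ve,\mu}\cdot\tilde G_{\ve,\nu},\qquad
I_3=\ve^{-2}\int_{M\setminus\CC}\psi J\,\nabla F(u_\ve)\cdot X_\ve,\\
I_4&=\int_\CC\psi J\big(\pa_ru_\ve\cdot\pa_rX_\ve+\ve^{-2}\nabla F(u_\ve)\cdot X_\ve\big).
\end{align*}

\emph{Step 1: convergence of the test field.} By \eqref{eq:apriori}, we can pass to a subsequence with the following property. Almost every $y\in\Gamma$ is good for all small $\ve$, with $h(y)\to0$ and $u_\ve(y,\cdot)\to u(y,\cdot)$ in $L^2$ and almost everywhere. We can arrange the same for almost every point of $\{0\}\times\Gamma_0$.

On such a line, and for $r\in\supp\zeta$, the averages in \eqref{eq:X} are
\begin{equation}\label{eq:Aeps}
A_{\ve,\pm}=\int k(s)\,u_\ve(y,h\pm s\rho_\ve)\ud s,\qquad\rho_\ve=\big(\ve^2w^2+(r-h)^2\big)^{1/2}.
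\end{equation}
Since $w$ is bounded, $\rho_\ve\to|r|$. Also $\Xi=O(e^{-\alpha|r-h|/\ve})$. By dominated convergence, $X_\ve\to X[u]$ in $L^2(M)$, and in $L^2(S)$ at $t=0$. Recall that $g^{0r}=0$ on the collar. By \eqref{eq:weak}, \eqref{eq:apriori} and Definition \ref{def:wp}, $I_1$ converges to the corresponding expression in $u$.

\emph{Step 2: derivatives of the test field.} We claim that
\begin{equation}\label{eq:Gtilde}
\|\tilde G_\ve-\pa X[u]\|_{L^2(S)}\le C\CDf_\ve^{1/2}+o(1),
\end{equation}
where $o(1)$ tends to zero in $L^2(0,T)$.

Write $\tilde G_\ve=\mathcal T_\ve G_\ve+S_\ve$. Here $S_\ve$ contains the terms in which the derivative falls on $\zeta$, $\omega$ or $Y$. It also contains $\zeta\pa_r\Xi$ outside $\CC$, which is $O(\ve^{-1}e^{-\alpha Z})$. These terms converge strongly by Step 1.

The linear operator $\mathcal T_\ve$ contains the terms in which the derivative falls on $u_\ve$. On tangential components it is bounded on $L^2(S)$, uniformly in $t$ and $\ve$, by \eqref{eq:lip}. For the normal component outside $\CC$, we use
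\[
\pa_rA_{\ve,\pm}=\pm\pa_r\rho_\ve\int s\,k(s)\,\pa_ru_\ve(y,h\pm s\rho_\ve)\ud s .
\]
Since $s\rho_\ve\ge|r-h|$, only points outside the core appear here. So this is indeed an operator applied to $G_\ve$, and it is uniformly bounded by \eqref{eq:max}. It follows that $\|\mathcal T_\ve(G_\ve-\pa u)\|_{L^2(S)}\le C\CDf_\ve^{1/2}$.

It remains to check that $\mathcal T_\ve\pa u+S_\ve\to\pa X[u]$ in $L^2(M)$. Fix a line as in Step 1 and a function $f\in L^2(-\delta,\delta)$. The variations of $\tau$, $w$ and $\Xi$ in the direction $f$ involve only its values on $\{|r-h|\le Z_1\ve\}$. By the proof of Lemma \ref{lem:rough}, their contribution has norm at most $C\|f\|_{L^2(|r-h|\le Z_1\ve)}$, which tends to zero.

The other terms are products of bounded, almost everywhere convergent coefficients with $f$, or with averages of $f$ as in \eqref{eq:Aeps}. These averages converge in $L^2$ to the corresponding averages at the points $\pm s|r|$. This is clear for continuous $f$, and follows in general from \eqref{eq:max}. Dominated convergence in $y$ proves \eqref{eq:Gtilde}.

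We also have $\tilde G_\ve\rightharpoonup\pa X[u]$ in $L^2(M)$. Since $\tilde G_\ve$ is bounded and $X_\ve\to X[u]$, it suffices to show that $\one_\CC\pa_rX_\ve\to0$ in $L^1(\{|r|>\eta\})$ for each $\eta>0$. A core that meets this set is bad or has $|h|\ge\eta/2$. By \eqref{eq:rough}, \eqref{eq:kgood} and \eqref{eq:kbad}, such a line satisfies $\int|\pa_rX_\ve|^2\ud r\le C_\eta\kappa_\ve$. Since $|\CC|\to0$, the Cauchy--Schwarz inequality gives the assertion.

Expand both factors of $I_2$ around their weak limits. The mixed terms tend to zero, and \eqref{eq:Gtilde} gives
\[
\limsup_{\ve\to0}\Big|I_2-\int_0^T\psi\,\CB(u,X[u])\ud t\Big|\le C\int_0^T\psi\,\CDf\ud t .
\]

\emph{Step 3: the potential outside the core.} By \eqref{eq:tangent} and the decay of $\Xi$, we have $|\nabla F(u_\ve)\cdot X_\ve|\le CF(u_\ve)+Ce^{-\alpha Z}$ outside $\CC$. Thus $|I_3|\le C\int\psi\CK_\ve\ud t+o(1)$.

\emph{Step 4: the core.} By \eqref{eq:rough} and \eqref{eq:kbad}, a bad line contributes at most $C\psi\kappa_\ve$ to $I_4$.

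On a good core, $\zeta=1$ and $r^2\le2h^2+2\ve^{3/2}$. By \eqref{eq:J} and \eqref{eq:rough}, we may replace $J(y,r)$ by $J(y,0)$ at a cost of at most $C\psi(\ve^{-1}h^2+\ve^{1/2})$. Now apply Theorem \ref{thm:cancel} with the function $z\mapsto Y(y,h+\ve z)$. Its value at $0$ is $O(|h|)$ and its derivative is $O(\ve)$. The line therefore contributes at most
\[
C\psi\big(\ve^{-1}D_{3Z}^2+\ve^{-1}h^2+\ve^{1/2}\big)\le C\psi\Big(\kappa_\ve+\int_{\ve Z<|r-h|<3\ve Z}e_\ve\ud r+\ve^{1/2}\Big),
\]
where we used \eqref{eq:coercive} and \eqref{eq:kgood}. The last integral is over a set outside the core, on which
\[
e_\ve\le C|G_\ve-\pa u|^2+C|\pa u|^2+\ve^{-2}F(u_\ve).
\]
The union of these sets has measure tending to zero. Hence $|I_4|\le C\int\psi\CDf_\ve\ud t+o(1)$. Adding the four terms completes the proof.
\end{proof}

\section{Identification of the limit}\label{sec:unique}

\subsection{A geometric estimate}
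The following lemma will be used for $\Sigma_\pm$ in the bulk and for $\CP$ on the wall.

\begin{Lemma}\label{lem:geom}
Let $\mathcal V$ be a compact submanifold of a Euclidean space. Let $\bar p(t)\in\mathcal V$, $\lambda(t)\perp T_{\bar p(t)}\mathcal V$ and $a(t)\in\R$ be of class $C^1$. For $p\in\mathcal V$ and $X\in T_p\mathcal V$, put $v=p-\bar p$ and $W=X-a\pa_t\bar p$. Then
\[
|\lambda\cdot v|\le C|v|^2,\qquad|\pa_t(a\lambda)\cdot v+\lambda\cdot X|\le C\big(|v|^2+|W|^2\big).
\]
The constant depends only on $\mathcal V$ and on the $C^1$ norms of $\bar p$, $\lambda$ and $a$.
\end{Lemma}

\begin{proof}
Let $\pi$ be the tangent projection of $\mathcal V$, extended smoothly, and let $\mathrm{II}$ be the second fundamental form at $\bar p$. With $v^\top=\pi(\bar p)v$, we have $v=v^\top+O(|v|^2)$. This gives the first bound. Next,
\[
\lambda\cdot X=\lambda\cdot\big(\pi(p)-\pi(\bar p)\big)X=a\lambda\cdot\mathrm{II}(v^\top,\pa_t\bar p)+O\big(|v|^2+|v||W|\big).
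\]
Differentiating $\pi(\bar p)(a\lambda)=0$ gives
\[
\pa_t(a\lambda)\cdot v=-a\lambda\cdot\mathrm{II}(\pa_t\bar p,v^\top)+O(|v|^2).
\]
The main terms cancel because $\mathrm{II}$ is symmetric.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $(u,\CDf)$ be any limit obtained in Section \ref{sec:energy}. In this proof $v=u-\bar u$, so that $v(0)=0$. We show that $v=0$ and $\CDf=0$. Write $\|\cdot\|$ for the norm of $L^2(S)$.

\emph{Step 1: identities for $\bar u$.} Integration by parts gives $\CW_{\bar u}(V)=\int_0^T\langle\lambda,V\rangle\ud t$, where
\[
\langle\lambda,V\rangle=-\int_{S\setminus\Gamma_0}J\,\Box_g\bar u\cdot V\ud x+\int_{\Gamma_0}J\big(\pa_r\bar u_-\cdot V_--\pa_r\bar u_+\cdot V_+\big)\ud y' .
\]
By \eqref{eq:wavemap} and \eqref{eq:trans}, the bulk density of $\lambda$ is normal to $\Sigma$, and its surface density is normal to $\CP$. Hence $\langle\lambda,a\pa_t\bar u\rangle=0$, and \eqref{eq:multiplier} yields
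\[
-\int_0^T\tfrac12\psi'\CH(\bar u,\bar u)\ud t=\psi(0)\CE_0+\int_0^T\tfrac12\psi\CR(\bar u,\bar u)\ud t .
\]
Subtracting this from \eqref{eq:limitenergy} gives
\begin{equation}\label{eq:rel1}
-\int_0^T\psi'\Big(\tfrac12\CH(v,v)+\CDf\Big)\ud t+\mathcal L\le\int_0^T\psi\Big(\tfrac12\CR(v,v)+C\CDf\Big)\ud t,
\end{equation}
where $\mathcal L=-\int_0^T\big(\psi'\CH(\bar u,v)+\psi\CR(\bar u,v)\big)\ud t$.

If $v$ is smooth on each side and $v(0)=0$, polarization of \eqref{eq:multiplier} gives
\begin{equation}\label{eq:rel2}
\begin{split}
\mathcal L&=\int_0^T\CB(v,\psi a\pa_t\bar u)\ud t+\CW_{\bar u}(\psi a\pa_tv)\\
&=\int_0^T\Big(\CB(v,\psi a\pa_t\bar u)-\langle\pa_t(\psi a\lambda),v\rangle\Big)\ud t .
\end{split}
\end{equation}
The first and last expressions are continuous in $v\in H^1(M_-\cup M_+)$. By density, they agree for our $v$.

\emph{Step 2: choice of the test field.} In \eqref{eq:Xlimit}, take
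\[
\omega=(a\pa_t\bar u_-,a\pa_t\bar u_+)\big|_\Gamma,\qquad Y=a\pa_t\bar u-\zeta\,\Phi(\bar u,A[\bar u])\,\omega .
\]
By \eqref{eq:pair}, $\omega$ is tangent to $\CP$. Thus $Y$ vanishes on $\Gamma$. It is smooth on each side, hence Lipschitz on $M$. It is also tangent to $\Sigma$ at $\bar u$, so $X[\bar u]=a\pa_t\bar u$.

Put $W=X[u]-X[\bar u]$. By Minkowski's inequality, the linear maps $u\mapsto A_\pm[u]$ are bounded at each time in $L^2$, together with their first derivatives on each side. The coefficients in \eqref{eq:Xlimit} are smooth and $\pa\bar u$ is bounded. Therefore
\begin{equation}\label{eq:W}
\begin{gathered}
\|W\|\le C\|v\|,\qquad\|\pa W\|\le C\big(\|v\|+\|\pa v\|\big),\\
|W_-|+|W_+|\le C\big(|v_-|+|v_+|\big)\quad\text{on }\Gamma .
\end{gathered}
\end{equation}
Since $u$ and $\bar u$ have the same initial data,
\[
\CW_u(\psi X[u])=\int_0^T\Big(\psi\langle\lambda,X[u]\rangle+\CB(v,\psi a\pa_t\bar u)+\CB(v,\psi W)\Big)\ud t .
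\]
Use this identity and Proposition \ref{prop:weak} to eliminate $\CB(v,\psi a\pa_t\bar u)$ from \eqref{eq:rel2}. Then \eqref{eq:rel1} becomes
\begin{multline}\label{eq:rel3}
-\int_0^T\psi'\mathcal F_0\ud t\le\int_0^T\psi\Big(\tfrac12\CR(v,v)+\CB(v,W)+C\CDf\\
+\langle\pa_t(a\lambda),v\rangle+\langle\lambda,X[u]\rangle\Big)\ud t,
\end{multline}
where
\[
\mathcal F_0=\tfrac12\CH(v,v)+\CDf+\langle a\lambda,v\rangle+\int_SJg^{0\nu}\pa_\nu v\cdot W\ud x .
\]

\emph{Step 3: conclusion.} Lemma \ref{lem:geom}, the bounds \eqref{eq:W} and the trace inequality give
\[
|\langle a\lambda,v\rangle|+\big|\langle\pa_t(a\lambda),v\rangle+\langle\lambda,X[u]\rangle\big|\le C\|v\|\big(\|v\|+\|\pa v\|\big).
\]
The last term of $\mathcal F_0$ obeys the same bound. For a large constant $C_1$, the function $\mathcal F=\mathcal F_0+C_1\|v\|^2$ is therefore comparable to $\|v\|^2+\|\pa v\|^2+\CDf$. Since $v(0)=0$,
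\[
-\int_0^T\psi'\|v\|^2\ud t\le2\int_0^T\psi\|v\|\,\|\pa_tv\|\ud t .
\]
Hence \eqref{eq:rel3} implies $-\int\psi'\mathcal F\le C_2\int\psi\mathcal F$, with $C_2>0$ independent of $\psi$. The choice $\psi=e^{-2C_2t}-e^{-2C_2T}$ satisfies $-\psi'-C_2\psi>0$. We conclude that $\mathcal F=0$ almost everywhere.

Thus $u=\bar u$ and $\int_0^T\CDf_\ve\ud t\to0$. The integral in Theorem \ref{thm:main} is bounded by $C\int_0^T\CDf_\ve\ud t$. Since every sequence $\ve\to0$ has such a subsequence, the whole family converges. \qed

\appendix
\section{}

\subsection{Adapted coordinates}\label{app:time}
Let $t_0$ be a time function with timelike gradient and compact level sets. Suppose that the spacetime and $\Gamma$ are defined on a slightly longer time interval. In normal coordinates around $\Gamma$, put
\[
t=t_0+\vartheta(r/\eta)\big(t_0(y,0)-t_0(y,r)\big).
\]
Here $\vartheta$ has compact support, equals $1$ near $0$, and satisfies $-\eta_1\le(s\vartheta(s))'\le1$. A logarithmic cutoff achieves this for any $\eta_1>0$. Then
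\[
\pa_yt=\pa_yt_0+O(\eta),\qquad|\pa_rt|\le(1+\eta_1)|\pa_rt_0|+O(\eta).
\]
So $\mathrm dt$ is timelike if we choose first $\eta_1$ and then $\eta$ small. Near $\Gamma$, the function $t$ is constant along normal geodesics. A slice of $t_0$ that is already ruled by these geodesics is unchanged. This applies to $\{t_0=0\}$ in flat spacetime when the wall starts at rest.

Choose a timelike vector field on $\Gamma$ on which $\mathrm dt=1$. Extend it independently of $r$, and patch it with the normal field of the slices, normalized in the same way. The flow of the resulting field gives the product structure and \eqref{eq:fermi}.

\subsection{Well-prepared data and smooth solutions}\label{app:data}
Let $u_0$ be smooth on each side, with traces $p_\pm(m(y'))$ for a smooth map $m:\Gamma_0\to\CM$. If minimal orbits are determined by their ends, such a map exists whenever \eqref{eq:pair} holds. Take the initial velocity $u_1$ and the initial value
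\[
u_0+\zeta(r)\big(q_{m(y')}(r/\ve)-p_\pm(m(y'))\big)\qquad\text{on }S_\pm .
\]
This function is Lipschitz. Its profile on each normal line is an additive version of the quasi-minimal connecting orbit of \cite{FLWZ}.

For $|r|>\ve^{3/4}$, it differs from $u_0$ by an exponentially small amount in $C^1$. For $|z|\le Z=\ve^{-1/4}$, the rescaled profile is $q_m+v$ with $|v|\le C\ve|z|$ and $|v'|\le C\ve$. Expanding around $q_m$, its energy on $I_Z$ is $\sigma+O(\ve^2Z^3)=\sigma+o(\ve)$. In this layer the tangential derivatives are bounded, the weight $r^2$ contributes $O(\ve^{1/2})$ to $\CE_\ve(0)$, and $b_\ve=O(\ve^{1/2})$. So the conditions of Definition \ref{def:wp} hold. They persist after sufficiently fine smoothing for each $\ve$.

To obtain smooth solutions of \eqref{eq:limit}, let $g$, $\Sigma_\pm$ and $\Gamma$ be analytic, with \eqref{eq:minimal}. Prescribe on $\Gamma$ analytic null-homotopic traces satisfying \eqref{eq:pair}, and analytic normal derivatives that are tangent to $\Sigma_\pm$ and satisfy \eqref{eq:trans}. Since $\Gamma$ is noncharacteristic, the Cauchy--Kovalevskaya theorem gives two wave maps near $\Gamma$. Extend their Cauchy data smoothly to $S$ and solve the wave map equation for a short time. By finite speed of propagation, the solutions agree with the analytic ones near $\Gamma$. Their restrictions to $M_\pm$ solve \eqref{eq:limit}.

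\subsection{Proof of Corollary \ref{cor:matrix}}
The potential $F(\A)=\frac14|\A^{\mathrm T}\A-\mathbf I|^2$ satisfies (H1) with $\Sigma_\pm=O^\pm(n)$, the orthogonal matrices of determinant $\pm1$. We use three facts from \cite[Sections 3, 4 and the Appendix]{FLWZ}.
\begin{itemize}
\item Up to translation, the minimal connecting orbits are
\[
\A_-\big(\mathbf I-2s(z)\,\mathbf n\otimes\mathbf n\big),\qquad s(z)=(1+e^{-\sqrt2z})^{-1},
\]
with $\A_-\in O^-(n)$ and $|\mathbf n|=1$.
\item The linearized operator splits into scalar operators of five types. The first four have the bounded solutions $s'$, $s$, $1-s$ and $1$, and occur with multiplicities $1$, $n-1$, $n-1$ and $\frac12(n-1)(n-2)$. The fifth is $-\pa_z^2+2$.
\item At a minimal pair, continuity of both $\A^{\mathrm T}\pa_r\A$ and $\pa_r\A\,\A^{\mathrm T}$ across the interface is equivalent to $\pa_r\A_+=\pa_r\A_-$.
\end{itemize}
By the first fact, $\CM=O^-(n)\times\R P^{n-1}$ and the endpoint map is an embedding. This gives (H3).

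For each of the first four scalar operators, the listed solution is positive and bounded, and the second solution given by reduction of order is unbounded. The fifth has no nonzero bounded solution. So the space of Jacobi fields has dimension $2n-1+\frac12(n-1)(n-2)=\dim\CM+1$. The map in (H2) is injective because the endpoint map is an immersion. Hence (H2) holds.

Finally, $SO(n)\times SO(n)$ acts transitively on $\CP$ by left and right multiplication. Thus \eqref{eq:trans} is the continuity condition in the third fact. \qed

\begin{thebibliography}{99}

\bibitem{BNO} G. Bellettini, M. Novaga and G. Orlandi, \emph{Time-like minimal submanifolds as singular limits of nonlinear wave equations}, Physica D 239 (2010), 335--339.

\bibitem{BDS} Y. Brenier, C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{Weak-strong uniqueness for measure-valued solutions}, Comm. Math. Phys. 305 (2011), 351--361.

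\bibitem{DJM} M. del Pino, R. L. Jerrard and M. Musso, \emph{Interface dynamics in semilinear wave equations}, Comm. Math. Phys. 373 (2020), 971--1009.

\bibitem{FLWZ} M. Fei, F. Lin, W. Wang and Z. Zhang, \emph{Matrix-valued Allen--Cahn equation and the Keller--Rubinstein--Sternberg problem}, Invent. Math. 233 (2023), 1--80.

\bibitem{FLS} J. Fischer, T. Laux and T. M. Simon, \emph{Convergence rates of the Allen--Cahn equation to mean curvature flow: a short proof based on relative entropies}, SIAM J. Math. Anal. 52 (2020), 6222--6233.

\bibitem{GJ} B. Galv\~ao-Sousa and R. L. Jerrard, \emph{Accelerating fronts in semilinear wave equations}, Rend. Circ. Mat. Palermo 64 (2015), 117--148.

\bibitem{J} R. L. Jerrard, \emph{Defects in semilinear wave equations and timelike minimal surfaces in Minkowski space}, Anal. PDE 4 (2011), 285--340.

\bibitem{KR} J. B. Keller and J. Rubinstein, \emph{Nonlinear wave motion in a strong potential}, Wave Motion 13 (1991), 291--302.

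\bibitem{LPW} F. Lin, X.-B. Pan and C. Wang, \emph{Phase transition for potentials of high-dimensional wells}, Comm. Pure Appl. Math. 65 (2012), 833--888.

\bibitem{Liu} Y. Liu, \emph{Phase transition of parabolic Ginzburg--Landau equation with potentials of high-dimensional wells}, Comm. Pure Appl. Math. 78 (2025).

\bibitem{Neu} J. C. Neu, \emph{Kinks and the minimal surface equation in Minkowski space}, Physica D 43 (1990), 421--434.

\bibitem{RSK1} J. Rubinstein, P. Sternberg and J. B. Keller, \emph{Fast reaction, slow diffusion, and curve shortening}, SIAM J. Appl. Math. 49 (1989), 116--133.

\bibitem{RSK2} J. Rubinstein, P. Sternberg and J. B. Keller, \emph{Reaction-diffusion processes and evolution to harmonic maps}, SIAM J. Appl. Math. 49 (1989), 1722--1733.

\bibitem{Sh} J. Shatah, \emph{Weak solutions and development of singularities of the $SU(2)$ $\sigma$-model}, Comm. Pure Appl. Math. 41 (1988), 459--469.

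\bibitem{SZ} J. Shatah and C. Zeng, \emph{Constrained wave equations and wave maps}, Comm. Math. Phys. 239 (2003), 383--404.

\bibitem{St} M. Struwe, \emph{Uniqueness for critical nonlinear wave equations and wave maps via the energy inequality}, Comm. Pure Appl. Math. 52 (1999), 1179--1188.

\bibitem{VS} A. Vilenkin and E. P. S. Shellard, \emph{Cosmic Strings and Other Topological Defects}, Cambridge University Press, 1994.

\bibitem{W1} X. Wang, \emph{The sharp-interface limit of the matrix-valued Allen--Cahn equation}, arXiv:2602.11485.

\bibitem{W2} X. Wang, \emph{Short-time existence and uniqueness for two-phase harmonic map heat flow with a prescribed moving interface}, arXiv:2610.07736.

\end{thebibliography}
\end{document}
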